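\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{remarks}{Remarks}

\title[Prime values of decomposable polynomials]{Prime values of polynomials\\ that split into linear factors}
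\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be an irreducible integer polynomial of degree $n$ in $m<n$ essential variables which is a product of linear factors over $\mathbf{C}$. We prove the Bateman--Horn conjecture for $F$ when $m>n/\sqrt2$, and a lower bound of the predicted order when $m\ge0.6811n$. Maynard proved the asymptotic formula for norm forms attached to a power basis when $m\ge3n/4$, and the lower bound for such forms in pure fields when $m\ge15n/22$. We allow every coset of every module in every number field.
\end{abstract}

\maketitle

\section{Introduction}

Let $F\in\Z[t_1,\dots,t_m]$ be irreducible of degree $n$, with no fixed prime divisor. Let $\pi_F(X)$ be the number of integer points $\bt\in(0,X]^m$ for which $|F(\bt)|$ is prime. The conjecture of Bateman and Horn \cite{BH}, in several variables, predicts that
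\begin{equation}\label{BH}
\pi_F(X)\;\sim\;\mf{S}\,\frac{X^m}{n\log X},\qquad
\mf{S}=\prod_p\Big(1-\frac{\nu(p)}{p^m}\Big)\Big(1-\frac1p\Big)^{-1},
\end{equation}
where $\nu(d)$ is the number of zeros of $F$ modulo $d$. The circle method proves this for nonsingular polynomials with $m$ much larger than $n$; see Birch \cite{Birch} and Destagnol and Sofos \cite{DS}. When $m<n$ the values of $F$ form a thin set, and few cases are known. Friedlander and Iwaniec \cite{FI} made the first advance on thin polynomials, with $t_1^2+t_2^4$. Heath-Brown \cite{HB} then treated $t_1^3+2t_2^3$, and with Moroz \cite{HBM} he treated all binary cubic forms.

Binary cubic forms split into linear factors over $\mathbf{C}$. We call any polynomial with this property \emph{decomposable}. In higher degree, the best results are those of Maynard \cite{May}, which concern the incomplete norm forms
\begin{equation}\label{power}
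N_{\Q(\omega)/\Q}(t_1+t_2\omega+\dots+t_m\omega^{m-1}),
\end{equation}
where $\omega$ is an algebraic integer of degree $n$. He proved \eqref{BH} for these when $m\ge3n/4$. If $\omega$ is the $n$th root of an integer, he also obtained a lower bound of the right order when $m\ge15n/22$.

In this article we treat all decomposable polynomials, homogeneous or not, and we lower both thresholds. Call $F$ \emph{nondegenerate} if it is not invariant under translation by a nonzero rational vector, so that all $m$ variables are essential. We prove

\begin{theorem}\label{main}
Let $F$ be an irreducible, nondegenerate, decomposable integer polynomial of degree $n$ in $m<n$ variables, with no fixed prime divisor.
\begin{enumerate}
\item[(i)] If $m/n>1/\sqrt2=0.7071\ldots$, then \eqref{BH} holds.
\item[(ii)] If $m/n>(\sqrt{61}-1)/10=0.6810\ldots$, then $\pi_F(X)\gg X^m/\log X$. In particular, $|F|$ takes infinitely many prime values.
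\end{enumerate}
\end{theorem}

\begin{remarks}
The subspaces of a given field that occur in \eqref{power}, together with their multiples by field elements, lie in a family of dimension at most $2n$. Theorem \ref{main} covers the whole Grassmannian, of dimension $m(n-m)$, and all translates. It also goes beyond \cite{May} for the forms \eqref{power} themselves. For instance, it gives the asymptotic formula when $(n,m)=(7,5)$, and infinitely many primes in every field when $(n,m)=(10,7)$.

We do not reach the ratio $2/3$ of binary cubic forms. Our constants, unlike Maynard's, are ineffective because we use Siegel's theorem.
\end{remarks}

\section{Statement of results}

Let $K$ be a number field of degree $n$ with ring of integers $\OO$. We fix an integral basis, identify $\OO$ with $\Z^n$, and write $|\cdot|$ for the Euclidean length. The absolute norm of an ideal or an element is denoted by $\N$. Fix a nonzero ideal $\mf{c}$ and elements $\omega_1,\dots,\omega_m\in\mf{c}$ that are linearly independent over $\Q$, with $m<n$. For $\omega_0\in\mf{c}$ put
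\begin{equation}\label{Fdef}
\xi(\bt)=\omega_0+t_1\omega_1+\dots+t_m\omega_m,\qquad F(\bt)=\frac{N_{K/\Q}(\xi(\bt))}{\N\mf{c}}.
\end{equation}
This polynomial has integer coefficients by Gauss's lemma.

Up to sign, every polynomial in Theorem \ref{main} has the shape \eqref{Fdef}. Indeed, scale one linear factor so that one of its coefficients is $1$, and let $K$ be the field generated by its coefficients. By irreducibility, $F$ is a rational multiple of the norm of this factor. Clear denominators, and take for $\mf{c}$ the ideal generated by the coefficients. Then \eqref{Fdef} has content $1$, and nondegeneracy gives the independence of $\omega_1,\dots,\omega_m$.

Theorem \ref{main} therefore follows from the next two theorems. Both hold uniformly over all $\omega_0\in\mf{c}$ with $|\omega_0|\ll X$ for which $F$ has no fixed prime divisor.

\begin{theorem}\label{asymptotic}
If $m>n/\sqrt2$, then
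\[
\pi_F(X)=(\mf{S}+o(1))\frac{X^m}{n\log X}.
\]
\end{theorem}

\begin{theorem}\label{lower}
If $m>(\sqrt{61}-1)n/10$, then for $X$ sufficiently large,
\[
\pi_F(X)\ge\frac{\mf{S}}{20}\cdot\frac{X^m}{n\log X}.
\]
\end{theorem}

Both rest on one bilinear estimate. Put
\[
k=n-m,\qquad \kappa=\frac kn,\qquad \kappa'=1-\frac{km}{n(m-k)}.
\]
Let $\mc{V}$ be the rational span of $\omega_1,\dots,\omega_m$. Let $L\colon K\to\Q^k$ be a linear map with kernel $\mc{V}$ and $L(\OO)=\Z^k$. For a sequence $(b_\beta)_{\beta\in\OO}$ supported on $|\beta|\le B$, we put
\[
\Delta(b)=B^{-n}\max\Big|\sum_{\beta\in\mc{C}\cap(\beta_0+q\OO)}b_\beta\Big|,
\]
the maximum being over all integers $q\ge1$, all $\beta_0\in\OO$, and all boxes $\mc{C}$ with sides parallel to the axes.

\begin{theorem}\label{bilinear}
Let $n>3k$ and $\eps>0$. Suppose that $A,B\ge2$ satisfy
\[
\kappa+\eps\le\frac{\log B}{\log AB}\le\kappa'-\eps.
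\]
Let $|a_\alpha|,|b_\beta|\le1$ be supported on $0<|\alpha|\le A$ and $|\beta|\le B$. Then, uniformly in $\mathbf{c}\in\Z^k$,
\[
\sum_{L(\alpha\beta)=\mathbf{c}}a_\alpha b_\beta\;\ll\;(AB)^m(\log A)^C\big(\Delta(b)+A^{-1}\big)^c,
\]
where $C,c>0$ and the implied constant depend only on $K$, $L$ and $\eps$.
\end{theorem}

\begin{remarks}
For $n>3k$, the hypotheses of Theorems \ref{asymptotic} and \ref{lower} say that $\kappa'>1/2$ and $\kappa'>2/5$ respectively. Either hypothesis implies $\kappa<0.32$.

The uniformity in $\omega_0$ means that, subject to local conditions, we may prescribe the values of any $k\le0.3189n$ coordinates of a prime element of $\OO$ in any integral basis.
\end{remarks}

\section{Outline of the arguments}

Put $x=X^n$. Our overall scheme is that of \cite{HB} and \cite{May}. We evaluate congruence sums to level almost $x^{1-\kappa}$, and we count values of $F$ with a factor of convenient size by replacing that factor with a sieve model. The error in this replacement is a bilinear form.

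The usual treatment of that form applies Cauchy's inequality and then counts the $\alpha$ with $L(\alpha\beta_1)=L(\alpha\beta_2)=0$. It handles factors of size $x^u$ with $\kappa<u<1-2\kappa$; beyond this range a typical pair $\beta_1,\beta_2$ admits no nonzero $\alpha$. See \cite{FM} for a discussion of this barrier. The method also needs an asymptotic formula for the count, and it is there that Maynard uses the power basis.

We begin instead with a shift, in the manner of Weyl and Vinogradov. For fixed $\alpha$, the equation $L(\alpha\beta)=\mathbf{c}$ is preserved by $\beta\mapsto\beta+th$ whenever $L(\alpha h)=0$. There are many such $h$ of length at most $H$ once $H$ slightly exceeds $A^{k/m}$. The bilinear form is then controlled by
\[
\sum_{\beta,h}G(\beta,h)\,\mc{N}(\beta,h),
\]
where $G$ is the absolute value of the mean of $b$ along the progression $\beta+th$, and $\mc{N}$ counts the $\alpha$ with $L(\alpha\beta)=L(\alpha h)=0$. The expected size of $\mc{N}$ is $A^{n-2k}(BH)^{-k}$, which is large up to $u=\kappa'$. Since $G$ is small on average, we need no asymptotic formula for $\mc{N}$. We need only know that $\mc{N}$ does not concentrate on a sparse set.

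For this we write a majorant of $\mc{N}$ as the integral of a nonnegative kernel. On the minor arcs, positivity lets us replace $G$ by a smooth majorant, after which $\beta$ and $h$ can be summed by Poisson's formula. Gaudet \cite[Proposition 8.1]{Gau} uses this device, with the orthogonality of class group characters as the kernel, to prove a large sieve inequality. What remains is a second moment of lattice point counts. We bound it by shrinking the two variables alternately, an elementary relative of Davenport's shrinking lemma \cite{Dav}.

In the sieve we follow Ford and Maynard \cite{FM}: a minorant for the primes needs to be valid only on integers with no factor of convenient size. We build our minorant from a divisor sum that vanishes on such integers when they have an even number of prime factors. As in \cite{Gau}, the main term left over then comes from products of three primes.

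\section{Preliminaries}

From now on we assume $n>3k$. Implied constants may depend on the fixed data and on $\eps$. The letters $c$ and $C$ denote small and large positive constants, which may change from line to line. We put
\[
x=X^n,\qquad z_0=\exp\sqrt{\log x},\qquad u(d)=\frac{\log d}{\log x},\qquad u(\mf{d})=u(\N\mf{d}).
\]

\subsection{Lattices and units}

For a lattice $\Lambda$ of rank $r$, let $\Lambda[Y]$ be the number of its points of length at most $Y$, and let $\lambda_1(\Lambda)$ be its first minimum. Covering a ball by smaller balls gives
\begin{equation}\label{shrink}
\Lambda[tY]\ll t^r\Lambda[Y]\quad(t\ge1),\qquad \Lambda[Y]\ll1+(Y/\lambda_1)^r.
\end{equation}
Let $\psi(y)=e^{-\pi|y|^2}$. By \eqref{shrink} and Poisson summation,
\begin{equation}\label{gauss}
\Lambda[Y]\asymp\sum_{v\in\Lambda}\psi(v/Y)=\frac{Y^r}{\det\Lambda}\sum_{v\in\Lambda^*}\psi(Yv)\ge\frac{Y^r}{\det\Lambda}.
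\end{equation}

A principal ideal has a generator whose conjugates all have comparable absolute values; we call it \emph{balanced}. A nonzero integral ideal has $O((\log2Y)^n)$ generators of length at most $Y$, for $Y\ge1$. Both facts follow from the unit theorem.

\subsection{The fundamental lemma and prime elements}

Let $P(z)=\prod_{p<z}p$. Suppose that a nonnegative sequence has congruence sums $g(d)\mc{X}+r_d$, where $g$ is a multiplicative density of bounded sieve dimension. The fundamental lemma \cite[Lemma 6.3]{IK} says that for $s\ge1$ its sum over the integers coprime to $P(z)$ is
\[
\mc{X}\prod_{p<z}(1-g(p))\,\{1+O(e^{-s})\}+O\Big(\sum_{d\mid P(z),\ d\le z^s}|r_d|\Big).
\]

Let $c_K$ be the residue of $\zeta_K(s)$ at $s=1$, and put
\[
V_0(z)=\prod_{p<z}\Big(1-\frac1p\Big),\qquad V_K(z)=\prod_{p<z}\prod_{\mf{p}\mid p}\Big(1-\frac1{\N\mf{p}}\Big).
\]
Mertens' theorem for $K$ gives $c_KV_K(z)\sim V_0(z)$. We also use the prime ideal theorem with its classical error term, and the following theorem of Mitsui \cite{Mit}. This form of it, uniform in $\mf{r}$, is \cite[Theorem 3.1.1]{Kai} combined with Siegel's bound for exceptional zeros.

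\begin{proposition}\label{mitsui}
Let $\mf{r}$ be a nonzero integral ideal, let $y\ge2$, and let $\mc{C}$ be a box inside the ball $|\beta|^n\le y\N\mf{r}$. Let $q\le(\log y)^E$, and let $\beta_0$ generate the $\OO$-module $\mf{r}/q\mf{r}$. Then
\[
\sum_{\substack{\beta\in\mc{C}\cap(\beta_0+q\mf{r})\\ \beta\mf{r}^{-1}\text{ prime}}}\log\N(\beta\mf{r}^{-1})
=\frac{\vol\mc{C}}{c_K\varphi_K(q)\N\mf{r}}+O_{K,E}\Big(\frac y{(\log y)^E}\Big),
\]
where $\varphi_K(q)=|(\OO/q\OO)^\times|$ and $\OO$ has covolume $1$.
\end{proposition}

\subsection{The lattices $\Lambda_\alpha$}

Write $L\xi=(\Tr(w_i\xi))_{i\le k}$, and let $\mc{W}$ be the span of the $w_i$. It is the orthogonal complement of $\mc{V}$ for the trace form. For $\alpha\in\OO$, let $T_\alpha$ be the $k\times n$ integer matrix of $\beta\mapsto L(\alpha\beta)$, and let $\Lambda_\alpha\subseteq\OO$ be its kernel. For a nonzero ideal $\mf{d}$ put $D(\mf{d})=[\Z^k:L(\mf{d})]$.

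If $\alpha\ne0$, then $\Lambda_\alpha$ has rank $m$, the index $D(\alpha)$ is the greatest common divisor of the maximal minors of $T_\alpha$, and
\begin{equation}\label{det}
\det\Lambda_\alpha=\det(T_\alpha T_\alpha^{\top})^{1/2}/D(\alpha)\ll|\alpha|^k.
\end{equation}
Let $\delta$ be the multiplicative function with $\delta(p^j)=p^{\lfloor(j-1)/3\rfloor}$ for $j\ge1$.

\begin{lemma}\label{index}
There is an integer $C_1\ge1$ such that for all nonzero $\mf{d}$ and $\alpha$,
\[
D(\mf{d})\mid C_1\delta(\N\mf{d}),\qquad \det\Lambda_\alpha\gg(\N\alpha)^\kappa/D(\alpha).
\]
\end{lemma}

\begin{proof}
Let $\sigma$ run over the embeddings of $K$ in its Galois closure, whose degree we call $d$. If $(e_j)$ is our integral basis, then
\[
T_\alpha=(\sigma w_i)_{i,\sigma}\cdot\operatorname{diag}(\sigma\alpha)\cdot(\sigma e_j)_{\sigma,j}.
\]
The last matrix is invertible, and the first has a nonzero minor on some set $I$ of $k$ columns. Hence $\alpha_I=\prod_{\sigma\in I}\sigma\alpha$ is a fixed linear combination of the maximal minors of $T_\alpha$. For a suitable $C_1$, the number $C_1\alpha_I/D(\alpha)$ is therefore an algebraic integer, and its conjugates are $O(\det\Lambda_\alpha)$.

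The Galois group permutes the embeddings transitively, so the absolute norm of this number is $(C_1(\N\alpha)^\kappa/D(\alpha))^d$. This proves the second claim. It also shows that
\[
v_p(D(\alpha))\le v_p(C_1)+\kappa v_p(\N\alpha)
\]
for every $p$. Given $\mf{d}$ and $p$, choose $\alpha\in\mf{d}$ with $p\nmid\N(\alpha\mf{d}^{-1})$. Since $D(\mf{d})\mid D(\alpha)$ and $\kappa<1/3$, the first claim follows.
\end{proof}

\section{The congruence sums}

In all sums, $\bt$ runs over the integer points of $(0,X]^m$. Put $\mf{n}(\bt)=\xi(\bt)\mf{c}^{-1}$, an integral ideal of norm $|F(\bt)|\ll x$. Let $g(\mf{d})$ be the density in $\Z^m$ of the points with $\mf{d}\mid\mf{n}(\bt)$. If there are any such points, they form a coset of
\[
\Gamma_{\mf{d}}=\{\bt\in\Z^m:\ t_1\omega_1+\dots+t_m\omega_m\in\mf{cd}\}.
\]
With $\mc{M}=\Z\omega_1+\dots+\Z\omega_m$, this lattice has index $\N\mf{d}/[\mf{c}:\mc{M}+\mf{cd}]$. The denominator divides $[\mc{V}\cap\OO:\mc{M}]\,D(\mf{cd})$, and $D(\mf{cd})$ divides $(\N\mf{c})^kD(\mf{d})$. By Lemma \ref{index}, the denominator thus divides $C_2\delta(\N\mf{d})$ for a fixed integer $C_2$. It also divides $\N\mf{d}$. Therefore, uniformly in $\omega_0$,
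\begin{equation}\label{density}
g(\mf{d})\ll\frac{\delta(\N\mf{d})}{\N\mf{d}},\qquad
g(\mf{d})=\frac1{\N\mf{d}}\quad\text{if $\N\mf{d}$ is squarefree and prime to $C_2$}.
\end{equation}

In particular $g(\mf{d})\ll p^{-2}$ if $\N\mf{d}=p^j$ with $j\ge2$. Inclusion--exclusion now gives
\[
\nu(p)p^{-m}=\#\{\mf{p}:\N\mf{p}=p\}\,p^{-1}+O(p^{-2}).
\]
So the sieve problem for $F$ has bounded dimension, $\mf{S}\asymp1$, and
\[
V(z)\coloneqq\prod_{p<z}(1-\nu(p)p^{-m})\sim\mf{S}V_0(z),
\]
all uniformly in $\omega_0$. Let $S(\mf{d},z)$ count the $\bt$ with $\mf{d}\mid\mf{n}(\bt)$ and $(F(\bt),P(z))=1$.

\begin{proposition}\label{typeI}
For $\eps>0$ there is $c>0$ such that
\begin{equation}\label{level}
\sum_{\N\mf{d}\le X^{m-\eps}}\big|\#\{\bt:\mf{d}\mid\mf{n}(\bt)\}-g(\mf{d})X^m\big|\ll X^{m-c}.
\end{equation}
If $z_0\le z\le x^c$, and $\N\mf{d}\le X^{m-\eps}$ is squarefree and prime to $P(z)$, then
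\begin{equation}\label{sifted}
S(\mf{d},z)=\frac{X^mV(z)}{\N\mf{d}}\{1+O(e^{-c/u(z)})\}+r(\mf{d}),
\qquad\sum_{\mf{d}}|r(\mf{d})|\ll X^{m-c}.
\end{equation}
\end{proposition}

\begin{proof}
We argue as in \cite{May}. A coset of a lattice $\Gamma\subseteq\Z^m$ of rank $m$ has
\[
X^m/\det\Gamma+O\big(1+(X/\lambda_1(\Gamma))^{m-1}\big)
\]
points in our cube. Put $y=X^{m-\eps}$. For $\N\mf{d}\le y$, Minkowski's theorem gives $\lambda_1(\Gamma_{\mf{d}})\ll y^{1/m}$. By the divisor bound, a nonzero vector of this length lies in $\Gamma_{\mf{d}}$ for at most $X^{o(1)}$ ideals $\mf{d}$. So the total error is
\[
\ll y+X^{m-1+o(1)}\sum_{0<|v|\ll y^{1/m}}|v|^{1-m}\ll X^{m-\eps/2m},
\]
which proves \eqref{level}.

For $d\mid P(z)$, the conditions $\mf{d}\mid\mf{n}(\bt)$ and $d\mid F(\bt)$ define $\nu(d)\le d^m$ cosets of a sublattice of index $d^m$ in $\Gamma_{\mf{d}}$. The errors, summed over $\mf{d}$ and over $d$ up to a small power of $X$, are still $O(X^{m-c})$. Now \eqref{sifted} follows from \eqref{density} and the fundamental lemma.
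\end{proof}

Call an integer $\ell$ \emph{regular} if $\ell>x/z_0$ and $p^2\nmid\ell$ for all $p\ge z_0$. Call $\bt$ regular if $|F(\bt)|$ is.

\begin{lemma}\label{regular}
All but $O(X^mz_0^{-1/n})$ points $\bt$ are regular.
\end{lemma}

\begin{proof}
As a polynomial in $t_1$, $F$ has degree $n$ and a fixed leading coefficient. If $|F(\bt)|\le x/z_0$, then $t_1$ is within $O(Xz_0^{-1/n})$ of a root, so these points are few enough.

If $p^2\mid F(\bt)\ne0$, then $\mf{n}(\bt)$ has a divisor of norm $p^j$ with $2\le j\le n$. By \eqref{density} and \eqref{level}, the divisors with $p\ge z_0$ and $p^j\le x^{2/3}$ account for $O(X^m/z_0)$ points. Those with $p^j>x^{2/3}$ have in all $O(x^{2/3})$ multiples of norm $O(x)$, and each multiple arises from $O((\log x)^n)$ points. This suffices because $m>2n/3$.
\end{proof}

\section{Comparison with the integers}

Let $U_r$ be the open set of points of $(0,\infty)^r$ for which some sum of distinct coordinates lies in $(\kappa,\kappa')$. We deduce the next proposition from Theorem \ref{bilinear} in Section \ref{sec:products}.

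\begin{proposition}\label{products}
Let $\Phi$ be a bounded function on $\R^r$ that vanishes outside a compact subset of $U_r$ and is continuous at almost every point of the hyperplane $u_1+\dots+u_r=1$. Then
\begin{multline*}
\sum_{\bt\text{ regular}}\ \sum_{p_1\cdots p_r=|F(\bt)|}\Phi(u(p_1),\dots,u(p_r))\\
=\frac{\mf{S}X^m}{\log x}\Big\{\int_{u_1+\dots+u_r=1}\Phi\,\frac{\diff u_1\cdots\diff u_{r-1}}{u_1\cdots u_r}+o(1)\Big\}.
\end{multline*}
\end{proposition}

Let $I\subset(\kappa,\kappa')$ be a compact interval, and let $\eta>0$ be small and fixed. Call $\ell$ \emph{$I$-free} if it has no divisor $d$ with $\log d/\log\ell\in I$. Let $\mc{S}$ be the set of regular $I$-free integers with no prime factor below $x^\eta$. Its elements are squarefree, and it contains every regular prime.

We consider weights $|\lambda(d)|\le2$ supported on squarefree $d\le x^{2/3}$. We require that, for each $j$, the value $\lambda(p_1\cdots p_j)$ be a fixed function of $u_i=u(p_i)$, locally constant away from finitely many hyperplanes $u_i=u_{i'}$ and $\sum_{i\in J}u_i=\theta$ with $0<\theta<1$. Put $\rho=1*\lambda$.

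\begin{proposition}\label{compare}
With an implied constant independent of $\eta$, we have
\[
\frac{\log x}{\mf{S}X^m}\sum_{|F(\bt)|\in\mc{S}}\rho(|F(\bt)|)
=\frac{\log x}{x}\sum_{\ell\in\mc{S},\ \ell\le x}\rho(\ell)+O(\eta)+o(1).
\]
\end{proposition}

\begin{proof}
Put $z=x^\eta$. First we prove the formula without the condition of being $I$-free. We have $\rho(\ell)\ll_\eta1$ when $\ell\ll x$ is prime to $P(z)$, so irregular values are negligible on both sides. At a regular point, the divisors of such a value $|F(\bt)|$ correspond bijectively to those of $\mf{n}(\bt)$. By \eqref{sifted}, the left side becomes
\[
V_0(z)(\log x)\sum_{(\N\mf{d},P(z))=1}\frac{\lambda(\N\mf{d})}{\N\mf{d}}+O(\eta^{-2}e^{-c/\eta})+o(1),
\]
since both $V_0(z)\log x$ and the sum of $|\lambda(\N\mf{d})|/\N\mf{d}$ are $O(1/\eta)$. The fundamental lemma gives the same expression for the right side, with integers in place of ideals. By Mertens' theorem in $K$ and in $\Q$, the two sums differ by $o(1)$.

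It remains to subtract the values that are not $I$-free. They have $r\ll1/\eta$ prime factors. For each $r$, their contribution to the left side is a sum of the kind in Proposition \ref{products}: we may confine $\Phi$ to a thin neighborhood of the hyperplane $\sum u_i=1$, and its discontinuities lie on finitely many other hyperplanes. By the prime number theorem, their contribution to the right side tends to the same integral.
\end{proof}

\section{The asymptotic formula: proof of Theorem \ref{asymptotic}}

\begin{proof}[Proof of Theorem \ref{asymptotic}]
Take $I=[0.32,0.5]$, and $\lambda(d)=\mu(d)$ for $d\le x^{1/3}$, with $\lambda(d)=0$ otherwise. Let $\ell\in\mc{S}$ and $\ell\ll x$. Then $\ell$ has no divisor in $[\ell^{0.32},\ell^{0.68}]$. Multiplying its prime factors together one at a time, we see that one of them exceeds $\ell^{0.68}$. So $\ell=pd$ with $d<x^{1/3}<p$, and $\rho(\ell)=\sum_{d'\mid d}\mu(d')$.

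Thus $\rho$ agrees with the indicator function of the primes in both sums of Proposition \ref{compare}. We apply Lemma \ref{regular} and the prime number theorem, and let $\eta\to0$.
\end{proof}

\section{The lower bound: proof of Theorem \ref{lower}}

Here we take $I=[0.32,0.4]$. Let $\ell\in\mc{S}$ with $\ell\ll x$. Write $\ell=p_1\cdots p_r$ with $p_1<\dots<p_r$, and put $v_i=\log p_i/\log\ell$. For each $J\subseteq\{1,\dots,r\}$ the sum $\sum_{i\in J}v_i$ lies in one of
\[
[0,0.32),\qquad(0.4,0.6),\qquad(0.68,1].
\]
We call $J$, and the corresponding divisor, \emph{small}, \emph{medium} or \emph{large} accordingly. For large $x$ these three kinds of divisor are separated by $x^{1/3}$ and $x^{2/3}$.

\subsection{A minorant for the primes}

Put
\[
\rho_0(\ell)=\frac12\sum_{d\mid\ell,\ d\le x^{1/3}}\mu(d)+\frac12\sum_{d\mid\ell,\ d\le x^{2/3}}\mu(d).
\]
The complements of the small sets are the large sets, so
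\[
\rho_0(\ell)=\frac{1-(-1)^r}2\sum_{J\text{ small}}(-1)^{|J|}.
\]
This is $1$ for $r=1$ and $0$ for even $r$.

Let $r\ge3$ be odd. Let $n_j$ be the number of small sets $J\not\ni1$ of size $j$ for which $J\cup\{1\}$ is not small. If such a set exists then $v_1>0.08$, and hence $j\le3$. Also $n_0=0$, because $v_1\le1/3$. Pairing $J$ with $J\cup\{1\}$, we get
\begin{equation}\label{rho0}
\rho_0(\ell)=-n_1+n_2-n_3.
\end{equation}

To cancel $n_2$ we use a device from Harman's sieve \cite[Chapter 3]{Har}. Put $z_1=x^{0.079}$. Let $\rho_1(\ell)$ be the sum of $\mu(d)$ over the divisors $q_1q_2q_3d\le x^{2/3}$ of $\ell$, where $d\mid P(z_1)$ and the $q_i$ are primes with
\begin{equation}\label{triples}
z_1\le q_1<q_2<q_3,\qquad q_2q_3\le x^{1/3}<q_1q_2q_3.
\end{equation}
Such a product $q_1q_2q_3$ is medium. A medium divisor stays medium when it is multiplied by a prime factor of $\ell$ below $z_1$. So the condition $q_1q_2q_3d\le x^{2/3}$ holds automatically. It follows that $\rho_1(\ell)$ is the number of triples \eqref{triples} if $p_1\ge z_1$, and is zero otherwise.

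In particular $\rho_1\ge0$, and $\rho_1\ge n_2$ in \eqref{rho0}. Hence $\rho=\rho_0-\rho_1$ equals $1$ if $\ell$ is prime and is at most $0$ otherwise. It has the form required in Proposition \ref{compare}.

\subsection{The loss from composite numbers}

For even $r$ we have $-\rho=\rho_1$. For $r=3$ we have $-\rho=n_1\le1$, with equality only if $v_2<0.32$ and $0.4<v_1+v_2<0.6$.

Let $r\ge5$ be odd. An index $i$ counted by $n_1$ has $v_i+v_1>0.4$, and so $v_i>0.2$. Three such indices would give $\sum v_i>0.4+0.4+0.2$. Therefore $n_1\le2$.

Given such an $i$, let $a<b$ be the two least indices outside $\{1,i\}$. At least three indices lie outside $\{1,i\}$, and their coordinates sum to less than $0.6$. So $v_a+v_b<0.4$, and $\{a,b\}$ is small. If $n_2\ge1$, then $n_1-n_2\le1\le\rho_1$. If $n_2=0$, then $\{1,a,b\}$ is small, and so $n_1\le n'$, where $n'$ counts the triples of distinct indices $i,a,b$ with
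\[
1<a<b,\qquad v_1+v_a+v_b<0.32,\qquad 0.4-v_1<v_i<0.32.
\]
In both cases,
\[
-\rho\le2\rho_1+n_3+n'.
\]

We now sum these bounds over $\ell\in\mc{S}$, $\ell\le x$. All totals below are in units of $x/\log x$, and we omit terms $o(1)$.

By the prime number theorem, with $v=v_1+v_2$, the terms with $r=3$ contribute at most
\[
\int_{0.4}^{0.6}\log\Big(\frac{0.32}{v-0.32}\Big)\frac{\diff v}{v(1-v)}
\le\frac{25}6\Big(0.2+0.28\log\frac87-0.08\log4\Big)<0.53.
\]

Each of $\rho_1$, $n_3$ and $n'$ counts tuples of prime factors with product at most $x^{0.64}$, and vanishes unless $\ell$ is prime to $P(z_1)$. We count the cofactors by Buchstab's asymptotic formula \cite[\S7.2]{MV}. Buchstab's function is less than $0.57$ on $[2,\infty)$, and $0.57/0.079<7.25$. So tuples whose logarithmic sizes $s_i$ lie in a region $\mc{R}$ contribute at most $7.25\int_{\mc{R}}\prod\diff s_i/s_i$.

For $\rho_1$ the region is $s_1<s_2<s_3$, $s_2+s_3<0.32$, $s_1+s_2+s_3>0.4$. This is a tetrahedron of volume $0.08^3/9$, with vertices
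\[
(\tfrac2{15},\tfrac2{15},\tfrac2{15}),\quad(0.16,0.16,0.16),\quad(0.08,0.16,0.16),\quad(0.08,0.08,0.24).
\]
The function $1/(s_1s_2s_3)$ is convex, so its mean over the tetrahedron is at most its mean over the vertices, which is below $452$. Hence $\rho_1$ contributes less than $0.187$.

For $n_3$, subtract $0.08$ from each of the four coordinates. For $n'$, use the coordinates $(0.32-v_i,\,v_1-0.08,\,v_a-0.08,\,v_b-0.08)$. In both cases the region is carried into the simplex
\[
0<y_1<y_2<y_3<y_4,\qquad y_2+y_3+y_4<0.08,
\]
of volume $0.08^4/432$. The integrand is at most $0.08^{-4}$, so each of $n_3$ and $n'$ contributes at most $7.25/432<0.017$.

\begin{proof}[Proof of Theorem \ref{lower}]
By these estimates, the main term on the right in Proposition \ref{compare} is at least
\[
1-0.53-2(0.187)-2(0.017)+o(1)=0.062+o(1).
\]
The sum on the left is at most $\pi_F(X)$. Taking $\eta$ sufficiently small completes the proof.
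\end{proof}

\section{Proof of Proposition \ref{products}}\label{sec:products}

\subsection{First reductions}

Both sides are positive functionals of $\Phi$. By approximation from above and below, a partition of unity and the Stone--Weierstrass theorem, it is enough to treat
\[
\Phi=\prod_{i\le r}u_i\phi_i(u_i),
\]
with smooth functions $\phi_i$ whose supports form a small box in $U_r$. If the box misses the hyperplane $\sum u_i=1$, there is nothing to prove. Otherwise, after renumbering, there is an $s$ with $1\le s<r$ such that
\begin{equation}\label{range}
u_1+\dots+u_s\quad\text{and}\quad1-u_{s+1}-\dots-u_r\quad\text{lie in }[\kappa+2\eps,\kappa'-2\eps]
\end{equation}
throughout the box, for some $\eps>0$.

Let $f_i(\mf{p})=u(\mf{p})\phi_i(u(\mf{p}))$ on prime ideals, and $f_i=0$ elsewhere. Put $b=f_1*\dots*f_s$. Let $a$ be the restriction of $f_{s+1}*\dots*f_r$ to ideals of squarefree norm. The sum we want is that of $(a*b)(\mf{n}(\bt))$ over regular $\bt$.

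A nonzero ideal of norm $O(x)$ has only $O(1)$ divisors in the support of $a$. So by Lemma \ref{regular} we may insert or remove the irregular points with $F(\bt)\ne0$ at will, here and with any bounded function in place of $b$.

\subsection{A model for $b$}

Put $\Psi=\phi_1*\dots*\phi_s$, the convolution being on $\R$. Define
\[
b^\sharp(\mf{b})=\frac{\Psi(u(\mf{b}))}{c_KV_K(z_0)\log x}\quad\text{if }(\N\mf{b},P(z_0))=1,
\]
and $b^\sharp(\mf{b})=0$ otherwise. This function is bounded. At regular points $u(\mf{n}(\bt))=1+o(1)$. Hence \eqref{sifted}, which applies by \eqref{range}, gives
\begin{align*}
\sum_{\bt\text{ regular}}(a*b^\sharp)(\mf{n}(\bt))
&=\frac{X^mV(z_0)}{c_KV_K(z_0)\log x}\Big\{\sum_{\mf{a}}\frac{a(\mf{a})}{\N\mf{a}}\Psi(1-u(\mf{a}))+o(1)\Big\}\\
&=\frac{\mf{S}X^m}{\log x}\{(\phi_1*\dots*\phi_r)(1)+o(1)\}.
\end{align*}
This is the required main term. It remains to treat $b^\flat=b-b^\sharp$.

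\begin{lemma}\label{SW}
Fix a nonzero ideal $\mf{r}$ and $E>0$. For $X^c\le B\le X$, any box $\mc{C}$ in the ball $|\beta|\le B$, any $q\ge1$ and any $\beta_0\in\mf{r}$, we have
\[
\sum_{0\ne\beta\in\mc{C}\cap(\beta_0+q\mf{r})}b^\flat(\beta\mf{r}^{-1})\ll_EB^n(\log x)^{-E}.
\]
\end{lemma}

\begin{proof}
The bound is trivial for $q>(\log x)^E$. For smaller $q$ we may assume that $\beta_0$ generates $\mf{r}/q\mf{r}$, since otherwise every term vanishes. Cut $\mc{C}$ by a grid of mesh $B(\log x)^{-2nE}$. As in Lemma \ref{regular}, the cells on which the norm is somewhere below $B^n(\log x)^{-nE}$ contribute acceptably.

On any other piece $\mc{C}'$, the quantity $u(\beta\mf{r}^{-1})$ equals a constant $u_0$ up to $O((\log x)^{-E})$, and we may replace it by $u_0$ in the smooth weights. We claim that the sums of $b$ and of $b^\sharp$ over $\mc{C}'$ are then both
\[
\frac{\Psi(u_0)\vol\mc{C}'}{c_K\varphi_K(q)\N\mf{r}\log x}+O_{E'}\big(B^n(\log x)^{-E'}\big)
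\]
for every $E'$. The lemma follows on taking $E'$ large.

For $b^\sharp$ the claim is the fundamental lemma, with level a small power of $x$, applied to the primes $p<z_0$ not dividing $q$. For $b$, fix the product $\mf{e}$ of the first $s-1$ prime ideals, which is prime to $q$. Then $\beta$ runs over a generating class of $\mf{er}/q\mf{er}$, subject to $\beta(\mf{er})^{-1}$ being prime. The weight vanishes unless $B^n/\N\mf{e}$ exceeds a fixed power of $x$. Proposition \ref{mitsui} evaluates the sum over $\beta$ as
\[
\frac{\phi_s(u_0-u(\mf{e}))\vol\mc{C}'}{c_K\varphi_K(q)\N(\mf{er})\log x}+O\Big(\frac{B^n}{\N\mf{e}\,(\log x)^{E'}}\Big).
\]
We sum over the factors of $\mf{e}$ by the prime ideal theorem, noting that $\sum1/\N\mf{e}\ll1$.
\end{proof}

\subsection{The contribution of $b^\flat$}

Fix integral representatives $\mf{r}$ of the ideal classes. For each $\mf{a}$, take the $\mf{r}$ in the class of $\mf{ac}$, and choose one balanced generator $\alpha$ of the integral ideal $(\N\mf{r})\mf{ac}\mf{r}^{-1}$. The factorizations $\mf{n}(\bt)=\mf{ab}$ then correspond to the equations
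\[
\alpha\beta=(\N\mf{r})\,\xi(\bt),\qquad\beta\in\mf{r},\qquad\mf{b}=\beta\mf{r}^{-1}.
\]
Fix $\mf{r}$ and a dyadic range $A/2<|\alpha|\le A$. Since $\alpha$ is balanced, $|\beta|\le B/2$ for some $B\asymp X/A$. By \eqref{range}, these $A$ and $B$ satisfy the hypothesis of Theorem \ref{bilinear}.

Let $\pi\colon K\to\Q^m$ be a linear map sending $\omega_1,\dots,\omega_m$ to the standard basis. A pair $(\alpha,\beta)$ occurs exactly when
\[
L(\alpha\beta)=(\N\mf{r})L(\omega_0)\qquad\text{and}\qquad
\pi(\alpha\beta/\N\mf{r}-\omega_0)\in\Z^m\cap(0,X]^m.
\]
The integrality condition depends only on $\alpha$ and $\beta$ modulo a fixed integer. We split $\alpha$ and $\beta$ into classes to this modulus, and into cubes of sides $A(\log x)^{-2}$ and $B(\log x)^{-2}$.

A pair of cubes on which the size condition is not constant involves only points $\bt$ within $O(X(\log x)^{-2})$ of the boundary of $(0,X]^m$. Each point has $O(1)$ factorizations, so all such pairs together contribute $O(X^m(\log x)^{-2})$.

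The rest is a sum of $(\log x)^{O(1)}$ bilinear forms of the shape in Theorem \ref{bilinear}. By Lemma \ref{SW}, in each of them the coefficients of $\beta$ satisfy $\Delta\ll_E(\log x)^{-E}$ for every $E$. So these too contribute $O(X^m(\log x)^{-2})$. This proves Proposition \ref{products}. \qed

\section{Proof of Theorem \ref{bilinear}}

\subsection{A second moment}

\begin{lemma}\label{second}
Let $\eps>0$. For $A\ge1$ and $Y\ge A^{k/m+\eps}$ we have
\[
J(A,Y)\coloneqq\sum_{0<|\alpha|\le A}\Lambda_\alpha[Y]^2\ll A^{n-2k}Y^{2m}(\log2A)^C.
\]
\end{lemma}

\begin{proof}
Put $\sigma=k/m+\eps$ and $\vartheta=2k\sigma/(n-2k)$. Since $m>2k$, we may assume $\eps$ so small that $\vartheta<1$. Put $f(A)=J(A,A^\sigma)/A^{n-2k+2m\sigma}$. By \eqref{shrink},
\begin{equation}\label{grow}
J(A,Y)\ll f(A)A^{n-2k}Y^{2m}\qquad\text{for }Y\ge A^\sigma.
\end{equation}
We will show that
\begin{equation}\label{descent}
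f(A)\ll1+f(A^\vartheta).
\end{equation}
After $O(\log\log3A)$ iterations the argument of $f$ is at most $2$. Hence $f(A)\ll(\log2A)^C$, and the lemma follows.

Let $Y=A^\sigma$ and $Z=AY$, so that
\begin{equation}\label{sizes}
A^{n-2k}Y^{2m}=Z^{n-2k}Y^n,\qquad Z^k=Y^nA^{-m\eps}.
\end{equation}
The sum $J(A,Y)$ counts triples $(\alpha,\beta_1,\beta_2)$ with $\alpha\beta_1,\alpha\beta_2\in\mc{V}$. By the divisor bound, a nonzero element has $O(A^\eps)$ factorizations $\alpha\beta$ with $|\alpha|\le A$ and $|\beta|\le Y$. So the number of triples with $\beta_1\beta_2=0$ is
\[
\ll A^n+A^\eps Z^m\ll Z^{n-2k}Y^n.
\]
For the other triples put $\gamma=\beta_2/\beta_1$ and $j=\dim(\mc{W}\cap\gamma\mc{W})$.

\emph{The case $j=0$.} Given $\beta_1$ and $\beta_2$, the element $\alpha$ is orthogonal to $\beta_1\mc{W}+\beta_2\mc{W}$, so it lies in a lattice of rank $n-2k$. We use \eqref{shrink} to reduce $A$ to $A'=A^\vartheta$, for which $(A')^{n-2k}=Y^{2k}$. Allowing for $\alpha=0$ and applying \eqref{grow}, we bound the number of these triples by
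\[
\ll(A/A')^{n-2k}\big(Y^{2n}+J(A',Y)\big)\ll A^{n-2k}Y^{2m}(1+f(A')).
\]

\emph{The case $1\le j\le k$.} Define the height of $\gamma$ as the least value of $\max(|\mu_1|,|\mu_2|)$ over all representations $\gamma=\mu_2/\mu_1$ with $\mu_i\in\OO$. We claim that $O(Q^{4k-2j})$ elements $\gamma$ of height at most $Q$ have the given $j$.

Consider the rational map $(w,w')\mapsto w/w'$ from the affine space $\mc{W}\times\mc{W}$ to the affine space $K$. Its fiber over such a $\gamma$ has dimension at least $j$. So all these $\gamma$ lie on a fixed variety over $\Q$ of dimension at most $2k-j$, which has $O(p^{2k-j})$ points modulo a prime $p$.

Choose $n+1$ primes $p\asymp Q^2$, all larger than a suitable multiple of $Q^2$. As $\N\mu_1\ll Q^n$, each denominator $\mu_1$ is invertible modulo at least one of them. If two fractions $\mu_2/\mu_1$ and $\mu_2'/\mu_1'$ have the same reduction modulo $p$, then $\mu_1\mu_2'-\mu_2\mu_1'$ lies in $p\OO$ and has length less than $p$. So it is zero, and the fractions are equal. This proves the claim.

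Now fix $\gamma$ of height in $(Q/2,Q]$, where $Q\ll Y$, and put $\xi=\alpha\beta_1$. The pair $(\xi,\gamma\xi)$ lies in $(\mc{V}\cap\OO)^2$ and has length $O(Z)$. The pairs of this form in $(\mc{V}\cap\OO)^2$ make up a lattice of rank $n-2k+j$, whose first minimum exceeds $Q/2$ by the definition of the height. The pair and $\alpha$ determine the triple. So heights in $(Q/2,Q]$ contribute
\[
\ll A^\eps Q^{4k-2j}(Z/Q)^{n-2k+j}=A^\eps Z^{n-2k}Z^jQ^{6k-3j-n}.
\]
Since $n\ge3k$, we have $6k-3j-n\le n-jn/k$, and the latter exponent is nonnegative. Also $Z^j\le Y^{jn/k}A^{-2\eps}$ by \eqref{sizes}. The contribution is thus $O(A^{-\eps}Z^{n-2k}Y^n)$. Summing over dyadic $Q$ completes the proof of \eqref{descent}.
\end{proof}

\subsection{A positive kernel}

Now let $A$ and $B$ be as in Theorem \ref{bilinear}. We may assume that $A$ is large. The endpoints $\kappa$ and $\kappa'$ correspond to $B=A^{k/m}$ and $(BA^{k/m})^k=A^{n-2k}$. Hence there is a constant $\eps_1>0$ such that $H=A^{k/m+\eps_1}$ satisfies
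\begin{equation}\label{H}
HA^{\eps_1}\le B,\qquad(BH)^k\le A^{n-2k-\eps_1}.
\end{equation}
Put
\[
\mc{N}(\beta,h)=\#\{\alpha\in\OO:\ |\alpha|\le2A,\ L(\alpha\beta)=L(\alpha h)=0\}.
\]

\begin{lemma}\label{positive}
Let $0\le G(\beta,h)\le1$ be supported on $|\beta|\le2B$, $|h|\le H$, and put $\overline G=(BH)^{-n}\sum G(\beta,h)$. Then for every $P\ge1$,
\[
\sum_{\beta,h}G(\beta,h)\mc{N}(\beta,h)\ll A^{n-2k}(BH)^m\big\{P^{6k+2}\,\overline G+(P^{-c}+A^{-c})(\log A)^C\big\}.
\]
\end{lemma}

\begin{proof}
Write $\T=\R/\Z$ and $\e(t)=e^{2\pi it}$. Let $W(\alpha)=\prod_i\max(0,1-|\alpha_i|/4A)$, where the $\alpha_i$ are the coordinates of $\alpha$. For $\theta,\theta'\in\T^k$ put
\[
\mc{K}(\beta,h;\theta,\theta')=\sum_\alpha W(\alpha)\,\e\big(\theta\cdot L(\alpha\beta)+\theta'\cdot L(\alpha h)\big).
\]
The phase is linear in $\alpha$, and $W$ has a nonnegative Fourier transform. Therefore
\[
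0\le\mc{K}\ll A^n,\qquad\mc{N}(\beta,h)\ll\iint\mc{K}\diff\theta\diff\theta'.
\]

For $Y\in\{B,H\}$, let $\mf{M}_Y$ be the set of $\theta$ within $P^2/(AY)$ of a rational point with common denominator at most $P$. Let $\mf{m}_Y$ be its complement. The measure of $\mf{M}_Y$ is $O(P^{3k+1}(AY)^{-k})$. So the trivial bound on $\mf{M}_B\times\mf{M}_H$ gives the first term in the lemma.

The rest of the domain is covered by $\mf{m}_B\times\T^k$ and $\T^k\times\mf{m}_H$. Since $\mc{K}\ge0$, we may replace $G$ there by a constant multiple of $\psi(\beta/B)\psi(h/H)$. This leaves
\begin{equation}\label{minor}
\sum_\alpha W(\alpha)\big(E_\alpha(B)R_\alpha(H)+R_\alpha(B)E_\alpha(H)\big),
\end{equation}
where $R_\alpha(Y)=\sum_{\beta\in\Lambda_\alpha}\psi(\beta/Y)$ and, by Poisson summation,
\begin{equation}\label{E}
E_\alpha(Y)=Y^n\int_{\mf{m}_Y}\sum_{v\in\Z^n}\psi\big(Y(T_\alpha^\top\theta-v)\big)\diff\theta.
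\end{equation}
The same expression with $\T^k$ in place of $\mf{m}_Y$ equals $R_\alpha(Y)$.

The term $\alpha=0$ in \eqref{minor} is $O((BH)^n)$, which is acceptable by \eqref{H}. From now on, sums over $\alpha$ run over the nonzero elements in the support of $W$. By Cauchy's inequality, \eqref{gauss} and Lemma \ref{second}, it suffices to prove
\begin{equation}\label{goal}
\sum_\alpha E_\alpha(Y)^2\ll A^{n-2k}Y^{2m}(P^{-c}+A^{-c})(\log A)^C.
\end{equation}

Consider first the terms of \eqref{E} with $v=T_\alpha^\top\theta_0$ for some $\theta_0\in\R^k$. These $\theta_0$ form the dual lattice of $T_\alpha\Z^n$, which contains $\Z^k$ with index $D(\alpha)$. By \eqref{det}, these terms integrated over all of $\T^k$ give exactly
\[
M_\alpha=Y^m/\det\Lambda_\alpha.
\]
The other terms of \eqref{E} therefore contribute at most $R_\alpha(Y)-M_\alpha$.

Call $\alpha$ \emph{good} if $D(\alpha)\le P$ and $\N\alpha\ge A^n/P$, and \emph{bad} otherwise. Let $\alpha$ be good. Its conjugates are $\gg A/P$ in absolute value. As $T_\alpha^\top y$ is the coordinate vector of $\alpha\sum y_iw_i$ in the dual basis, we have $|T_\alpha^\top y|\gg A|y|/P$. Each $\theta_0$ has denominator at most $P$, so $Y|T_\alpha^\top(\theta-\theta_0)|\gg P$ on $\mf{m}_Y$. Bounding the tail of the Gaussian, we obtain for every $\alpha$
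\begin{equation}\label{three}
E_\alpha(Y)\ll(R_\alpha(Y)-M_\alpha)+P^{-1}M_\alpha+\mathbf{1}_{\alpha\text{ bad}}\,M_\alpha.
\end{equation}

For the first term, put $U=\lfloor A^{\eps_1/2}\rfloor$. Since $\psi$ decreases along each ray,
\[
\sum_{0\ne v\in\Lambda_\alpha^*}\psi(Yv)\le\frac1U\sum_{v\in\Lambda_\alpha^*}\psi(Yv/U).
\]
By \eqref{gauss} this says that $R_\alpha(Y)-M_\alpha\le U^{m-1}R_\alpha(Y/U)$. Lemma \ref{second} still applies at the scale $Y/U$, and gives
\[
\sum_\alpha(R_\alpha(Y)-M_\alpha)^2\ll U^{-2}A^{n-2k}Y^{2m}(\log A)^C.
\]
The second term of \eqref{three} is also covered by Lemma \ref{second}, because $M_\alpha\le R_\alpha(Y)$.

For the third, put $\Theta(\alpha)=D(\alpha)(A^n/\N\alpha)^\kappa$. Then $M_\alpha\ll Y^mA^{-k}\Theta(\alpha)$ by Lemma \ref{index}, and $\Theta(\alpha)\gg P^\kappa$ for bad $\alpha$. There are at most $\tau_n(\ell)$ ideals of norm $\ell$, and $5\kappa/2<1$. So Lemma \ref{index} also gives
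\[
\sum_\alpha\Theta(\alpha)^{5/2}\ll A^n(\log A)^n\sum_{\ell\ll A^n}\frac{\tau_n(\ell)\delta(\ell)^{5/2}}{\ell}\ll A^n(\log A)^C,
\]
where we bound the last sum by an Euler product, using $\delta(p^j)^{5/2}p^{-j}\le p^{-(j+5)/6}$. Hence the sum of $\Theta(\alpha)^2$ over bad $\alpha$ is $O(P^{-\kappa/2}A^n(\log A)^C)$. This proves \eqref{goal}.
\end{proof}

\subsection{Averages along progressions}

Put $T=\lfloor B/H\rfloor$ and $\Delta=\min(1,\Delta(b)+A^{-1})$. For $|h|\le H$ we now take
\begin{equation}\label{G}
G(\beta,h)=\Big|\frac1T\sum_{1\le t\le T}b_{\beta+th}\Big|.
\end{equation}
This vanishes unless $|\beta|\le2B$.

\begin{lemma}\label{lines}
For this $G$ we have $\overline G\ll\Delta^c$.
\end{lemma}

\begin{proof}
Put $\widehat b(y)=\sum b_\beta\e(-\beta\cdot y)$. By Parseval's identity,
\begin{equation}\label{parseval}
\sum_{\beta,h}G(\beta,h)^2=\int_{\T^n}|\widehat b(y)|^2\sum_{|h|\le H}\Big|\frac1T\sum_{1\le t\le T}\e(th\cdot y)\Big|^2\diff y.
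\end{equation}
Let $\eta=\Delta^{c_1}$ for a small constant $c_1$. We may assume that $\eta$ is small. By \eqref{H}, both $T$ and $H$ exceed a large power of $1/\eta$. Let $\mc{E}$ be the set of $y$ for which at least $\eta H^n$ vectors $|h|\le H$ satisfy $\|h\cdot y\|\le1/(\eta T)$, where $\|\cdot\|$ is the distance to $\Z$. Outside $\mc{E}$ the sum over $h$ is $O(\eta H^n)$, so this part of \eqref{parseval} is $O(\eta(BH)^n)$.

Let $y\in\mc{E}$ and $i\le n$. Fixing the other coordinates of $h$ suitably, we find that $h_iy_i$ lies in one arc of length $2/(\eta T)$ for $\gg\eta H$ integers $|h_i|\le H$. By Vinogradov's lemma \cite[Lemma 3.2]{GT}, this implies that some positive integer $q_i\le\eta^{-C}$ satisfies $\|q_iy_i\|\le\eta^{-C}/(TH)$.

Thus $y$ is within $\eta^{-C}/B$ of a rational point with denominator at most $\eta^{-C}$. It follows that $\mc{E}$ has measure $O(\eta^{-C}B^{-n})$. Splitting into residue classes and summing by parts, we also get $\widehat b(y)\ll\eta^{-C}B^n\Delta$ on $\mc{E}$. So \eqref{parseval} is
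\[
\ll(BH)^n(\eta+\eta^{-C}\Delta^2)\ll\eta(BH)^n
\]
if $c_1$ is small enough. Cauchy's inequality gives the result.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{bilinear}]
Fix $\alpha$ with $0<|\alpha|\le A$. The set of $\beta$ with $L(\alpha\beta)=\mathbf{c}$ is invariant under translation by $\Lambda_\alpha$. So for each $h\in\Lambda_\alpha$ with $|h|\le H$, and with $G$ as in \eqref{G},
\[
\Big|\sum_{L(\alpha\beta)=\mathbf{c}}b_\beta\Big|\le\sum_{L(\alpha\beta)=\mathbf{c}}G(\beta,h).
\]
By \eqref{gauss} and \eqref{det} there are $\gg H^mA^{-k}$ such $h$. We average over them and sum over $\alpha$.

For given $\beta$ and $h$, the difference of any two elements $\alpha$ that occur is counted by $\mc{N}(\beta,h)$. So at most $\mc{N}(\beta,h)$ of them occur. Lemmas \ref{positive} and \ref{lines} now give
\begin{align*}
\sum_{L(\alpha\beta)=\mathbf{c}}a_\alpha b_\beta
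&\ll\frac{A^k}{H^m}\sum_{\beta,h}G(\beta,h)\mc{N}(\beta,h)\\
&\ll(AB)^m\big\{P^{6k+2}\Delta^c+(P^{-c}+A^{-c})(\log A)^C\big\}.
\end{align*}
Choosing $P$ to be a small power of $1/\Delta$ proves the theorem.
\end{proof}

\end{document}
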